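\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\hol}{\mathscr{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}

\title[Uniform symbolic topologies]{Uniform symbolic topologies on complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We combine integral formulas built from residue currents with $L^2$-estimates to compare symbolic and ordinary
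powers of ideals on a singular complex space $X$. If $X$ is locally irreducible, e.g., normal, then
$\fa^{(b\ell)}\subset\fa^{\ell}$ for all ideals $\fa\subset\hol_{X,x}$ and all $\ell$, with one constant $b$ for all $x$ in
a given compact set. The proof rests on a theorem of Ohsawa--Takegoshi type for extension from a point, in which
the estimate does not degenerate at the singular locus. It follows that every normal domain essentially of finite
type over a field of characteristic zero has the uniform symbolic topology property.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a Noetherian ring and let $\fa\subset A$ be an ideal. The \emph{symbolic power} $\fa^{(k)}$ consists of all
$u\in A$ such that $hu\in\fa^k$ for some $h\in A$ that is a non-zerodivisor on $A/\fa$. If $A$ is a local ring of a
complex manifold and $\fa$ is prime, these are the germs that vanish to order $k$ along the variety of $\fa$.
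Clearly $\fa^k\subset\fa^{(k)}$. A theorem of Ein--Lazarsfeld--Smith \cite{ELS} and Hochster--Huneke \cite{HH} goes in
the opposite direction: \emph{If $A$ is a regular ring of dimension $n\geq 1$ that contains a field, then}
\begin{equation}\label{eq:ELS}
\fa^{(n\ell)}\subset\fa^{\ell}
\end{equation}
\emph{for all ideals $\fa$ and all $\ell\geq 1$.}

In singular rings \eqref{eq:ELS} is false. One says that $A$ has the \emph{uniform symbolic topology property} if there is
an integer $b$ such that
\begin{equation}\label{eq:USTP}
\fp^{(b\ell)}\subset\fp^{\ell}
\end{equation}
for all prime ideals $\fp$ and all $\ell\geq1$. Swanson \cite{Sw} proved that \eqref{eq:USTP} holds with $b$ depending on
$\fp$ whenever the two filtrations define the same topology, as they do on a normal variety.
Huneke, Katz, and Validashti \cite{HKV} raised the problem of choosing $b$ independently of $\fp$, and solved it for a large
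class of isolated singularities. The central case of the problem is that of normal domains; see \cite{DDGHN}, \cite{HK},
and \cite{P2}. Positive answers have been obtained for certain abelian extensions of regular rings by Huneke--Katz
\cite{HK}, and for diagonally $F$-regular algebras by Carvajal-Rojas--Smolkin \cite{CRS}. In positive characteristic, Polstra
\cite{P2} has treated normal domains with a finite extension that is strongly $F$-regular outside isolated points.
For arbitrary singularities, \eqref{eq:ELS} holds once the left hand side is multiplied by a power of the Jacobian ideal
that grows with $\ell$, see \cite{HH} and Takagi \cite{Ta}. There is also a uniform comparison between the symbolic powers of
two nested primes on a normal variety, due to Polstra \cite{P1}.

As far as we know, the problem has remained open for normal complex varieties with non-isolated singularities.
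In this paper we solve it for all normal varieties in characteristic zero and for all normal complex spaces. The
result holds for arbitrary ideals, and normality can be weakened to a condition that is also necessary.

\begin{center}
---
\end{center}

The analytic fact behind \eqref{eq:ELS} is the Ohsawa--Takegoshi theorem \cite{OT} for a point: If $\varphi$ is
plurisubharmonic in a ball in $\C^n$ and $\varphi(x)>-\infty$, then there is a holomorphic function $f$ in the ball with
\begin{equation}\label{eq:OT}
f(x)=1,\qquad \int|f|^2e^{-2\varphi}\,dV\leq Ce^{-2\varphi(x)},
\end{equation}
where $C$ only depends on the ball. At regular points of a singular space one can obtain such an estimate with a
constant that blows up at the singular locus; this corresponds to the Jacobian factor above. We show that the
blow-up can be traded for a fixed factor in the exponent.

Recall that a reduced complex space $X$ is \emph{locally irreducible} if all the rings $\hol_{X,x}$ are domains. Normal
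spaces are locally irreducible. A function on $X$ is plurisubharmonic if it is locally the restriction of a
plurisubharmonic function in a local embedding; we also require that it is not identically $-\infty$ on any non-empty open set.

\begin{theorem}\label{thm:ext}
Let $V$ be a locally irreducible analytic subset of pure dimension $n$, $0<n<N$, of a neighborhood of the closure of
the unit ball $B\subset\C^N$. There is a number $\lambda\geq1$, depending only on $V$, with the following property.
For any balls $D'\Subset D\subset B$ there is a constant $C$ such that if $\varphi\leq0$ is plurisubharmonic on $V\cap D$,
$x\in V\cap D'$, and $\varphi(x)>-\infty$, then there is an $f\in\hol(D')$ with
\begin{equation*}
f(x)=1,\qquad \int_{V\cap D'}|f|^2e^{-2\varphi}\,dV\leq Ce^{-2\lambda\varphi(x)}.
\end{equation*}
\end{theorem}

Notice that $x$ may be a singular point. In general one cannot take $\lambda=1$, see Example~\ref{ex:Ak}.

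Our starting point is the idea underlying the explicit Serre duality of Ruppenthal, Samuelsson Kalm, and Wulcan
\cite{RSW}, which builds on the Koppelman formulas of Andersson--Samuelsson \cite{AS}. In \cite[Section~6.1]{RSW}, functionals
on holomorphic functions on $V$ are realized as integration against currents $\omega\wedge\xi$. Here $\omega$ is one
fixed principal value current, a \emph{structure form}, which carries all the singularities of $V$, and $\xi$ is a
smooth form made from a weight that one is free to choose. We apply this to point evaluations, and let the weight
depend on an ideal or on a moving point. Since $\omega$ stays the same, the resulting division theorems have exponents
that only depend on $V$.

The rest of the proof takes place on a resolution $p\colon Y\to V$. There the $L^2$-theory produces sections of a positive line
bundle $L$. Regarded as functions, all these sections vanish on $V_{sing}$, so none of them can serve as $f$. Instead we
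approximate a full system of generators of $p_*L$ at $x$ by sections that are square integrable against $e^{-2\varphi}$.
The division theorem expresses the new sections in the old ones, and $f$ is the determinant of the
coefficients. To construct the sections we must control $e^{-2\varphi}$ on all the sheets of $V$ that pass
close to $x$, knowing only $\varphi(x)$. This is the purpose of Proposition~\ref{prop:fiber}, and it is where local irreducibility
enters.

\begin{center}
---
\end{center}

When applied to multiples of $\log|u|$, where $u$ belongs to a symbolic power, the extension theorem leads to our main result.

\begin{theorem}\label{thm:main}
For a reduced complex space $X$ the following are equivalent.
\begin{itemize}
\item[(i)] $X$ is locally irreducible.
\item[(ii)] For each compact set $K\subset X$ there is an integer $b\geq 1$ such that
\begin{equation*}
\fa^{(b\ell)}\subset\fa^{\ell}
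\end{equation*}
for all $x\in K$, all ideals $\fa\subset\hol_{X,x}$, and all $\ell\geq1$.
\end{itemize}
\end{theorem}

Since normality is an open condition, every normal analytic local ring thus has the uniform symbolic
topology property. The uniformity in $x$ gives the corresponding algebraic statement.

\begin{theorem}\label{thm:alg}
Let $A$ be a normal domain that is essentially of finite type over a field of characteristic zero. Then there is an
integer $b\geq 1$ such that $\fa^{(b\ell)}\subset\fa^{\ell}$ for all ideals $\fa\subset A$ and all $\ell\geq1$.
\end{theorem}

\begin{remark}
The problem in \cite{HKV} is also meaningful in positive and mixed characteristic, and for general complete normal local domains.
Our methods are analytic and we make no claims about these cases. The constant $b$ that we obtain is very large.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:ext}, $V$ is as in Theorem~\ref{thm:ext}. It is an analytic subset of a ball
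$\Omega\supset\overline B$, which we shrink a finite number of times without further mention. We let $\J_V$ be its radical
ideal sheaf. The letters $D,D',D''$ denote balls contained in $B$.

All objects attached to $V$ in this section are chosen once and for all. The \emph{exponents} $\mu,\mu',\kappa,\Lambda,\lambda$
below depend only on these objects; in particular they do not depend on the balls. The positive \emph{constants} $C$ and $c$ may
depend on the balls and may change from line to line, but they never depend on the plurisubharmonic function or on the points under
consideration.

\subsection{Residue currents and structure forms}\label{ssec:res}

Let $\I\neq0$ be the ideal sheaf generated by a tuple $f_1$ of holomorphic functions in $\Omega$. We can extend $f_1$ to a finite free
resolution
\begin{equation*}
\cdots\longrightarrow\hol(E_2)\stackrel{f_2}{\longrightarrow}\hol(E_1)\stackrel{f_1}{\longrightarrow}\hol_\Omega
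\end{equation*}
of $\hol_\Omega/\I$. Given Hermitian metrics on the $E_k$, Andersson and Wulcan \cite{AW1} construct currents
$U=\sum U_k$ and $R=\sum R_k$ in $\Omega$, where $U_k$ and $R_k$ take values in $E_k$ and have bidegrees $(0,k-1)$ and
$(0,k)$. By \cite[Theorem~1.1]{AW1}, a holomorphic function $\Phi$ is a section of $\I$ if and only if $\Phi R=0$.

If $\I=\J_V$, then by \cite[Proposition~3.3]{AS}, see also \cite[Section~2.3]{RSW},
\begin{equation}\label{eq:structure}
R\wedge d\zeta_1\wedge\cdots\wedge d\zeta_N=i_*\omega,
\end{equation}
where $i\colon V\to\Omega$ is the inclusion and the structure form $\omega$ is an almost semi-meromorphic current on $V$. This means that
$\omega=\pi_*T$, where $\pi\colon\tilde V\to V$ is a proper modification with $\tilde V$ smooth and $T$ is a semi-meromorphic
current. Of $T$ we will only use that it is a current on a manifold, and so has finite order on compact sets.

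\subsection{Weighted integral formulas}\label{ssec:weights}

We consider forms in $\zeta\in D$ that depend holomorphically on a parameter $z\in D'$, where $D'\Subset D$. Let $\delta_{\zeta-z}$ be
contraction with $2\pi i\sum(\zeta_j-z_j)\partial/\partial\zeta_j$ and let $\nabla=\delta_{\zeta-z}-\dbar$; then $\nabla^2=0$.
A smooth form $g=g_{0,0}+\cdots+g_{N,N}$ is a \emph{weight} if $\nabla g=0$ and $g_{0,0}=1$ for $\zeta=z$. Products of weights
are weights. There is a weight $g^0$, defined for $z$ in a neighborhood of $\overline{D'}$, whose support in $\zeta$ is contained in
a fixed compact set $K\subset D$; see \cite{A} or \cite[Section~2.4]{RSW}.

We will use the following division-interpolation formula from \cite{A} and \cite[Section~5]{AW1}; cf.\ \cite[Section~2.5]{RSW}.

\begin{proposition}\label{prop:formula}
Let $\I$, $U$, and $R$ be as above. There are matrices $H^0$ and $H^1$ of $(*,0)$-forms in $\zeta$, with coefficients
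that are holomorphic in $\Omega\times\Omega$, such that
\begin{equation}\label{eq:formula}
\Phi(z)=f_1(z)\int_\zeta\Phi\,H^1U\wedge g+\int_\zeta\Phi\,H^0R\wedge g,\qquad z\in D',
\end{equation}
for every $\Phi\in\hol(D)$ and every weight $g$ with compact support in $D$.
\end{proposition}

Take $\I=\J_V$ and let $h\in\hol(V\cap D)$. By Cartan's Theorem~B, $h$ has a holomorphic extension $\Phi$ to $D$. Since $f_1=0$ on $V$,
it follows from \eqref{eq:structure} and \eqref{eq:formula} that
\begin{equation}\label{eq:trace}
h(z)=\int_V h\,\omega\wedge\xi(g),\qquad z\in V\cap D'.
\end{equation}
Here $\xi(g)$ is the $(0,*)$-form obtained by factoring out $d\zeta_1\wedge\cdots\wedge d\zeta_N$ from $H^0\wedge g$. The operation $\xi$
is defined on all forms and is given by a fixed matrix of holomorphic functions in $\Omega\times\Omega$. In the
terminology of \cite{RSW}, $\omega\wedge\xi(g)$ is a compactly supported section of $\mathscr B^{n,n}_V$ that represents evaluation at
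$z$ under the trace map.

\subsection{A resolution of singularities}\label{ssec:resol}

By Hironaka's theorem, \cite{Hi}, \cite{BM2}, there is a tuple $\gamma=(\gamma_0,\ldots,\gamma_M)$ of holomorphic functions in $\Omega$,
generically non-vanishing on $V$, such that the blow-up
\begin{equation*}
p\colon Y\to V
\end{equation*}
of the ideal $\fc=(\gamma)\subset\hol_V$ is a manifold. Thus $Y$ is a submanifold of $\Omega\times\mathbb P^M$, and it inherits a distance $d$ and the
K\"ahler form $\theta=i\partial\dbar|z|^2+\theta_{FS}$. Functions on $V$ are regarded also as functions on $Y$, and we
put $Y_D=p^{-1}(V\cap D)$.

Since $V$ is locally irreducible, its normalization is a homeomorphism. Hence, by Zariski's main theorem, \emph{the fibers of $p$ are
connected}.

Let $L$ be the line bundle on $Y$ whose sheaf of sections is the ideal $\fc^\nu\hol_Y$, equipped with the smooth metric
\begin{equation*}
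|s|_L^2=|s|^2|\gamma|^{-2\nu}e^{-\nu|z|^2}.
\end{equation*}
It is the restriction of $\hol(\nu)$ to $Y$ and its curvature form is $\nu\theta$. If $\nu$ is large, then by the relative version
of Serre's vanishing theorem, \cite{GR}, the sheaf $p_*L$ is generated by the monomials of degree $\nu$ in $\gamma$. We denote these by
$e=(e_1,\ldots,e_r)$, so that
\begin{equation}\label{eq:pushL}
p_*L=(e_1,\ldots,e_r)\subset\hol_V.
\end{equation}
Notice that $c\leq|e|_L\leq C$ and $|s|\leq C|s|_L$ over $B$. One more largeness condition on $\nu$ is imposed in
Section~\ref{ssec:L2}.

Finally, we apply the \L ojasiewicz inequality, see \cite[Section~6]{BM1}, to the real analytic function $|p(y_1)-p(y_2)|^2$ on $Y\times Y$.
It gives an exponent $\kappa\geq1$ such that for all $y_1,y_2\in p^{-1}(\overline B)$ there are $y_1',y_2'\in Y$ with
\begin{equation}\label{eq:Loj}
p(y_1')=p(y_2'),\qquad d(y_1,y_1')+d(y_2,y_2')\leq C|p(y_1)-p(y_2)|^{1/\kappa}.
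\end{equation}

\subsection{$L^2$-estimates}\label{ssec:L2}

Cover $p^{-1}(\overline B)$ by finitely many coordinate charts. By cutting off functions of the form $n\log|w-w(y)|-C$, where $w$ are the
coordinates, we get for each $y\in p^{-1}(\overline B)$ a function $G_y\leq0$ such that
\begin{equation*}
|G_y-n\log d(\cdot,y)|\leq C,\qquad i\partial\dbar G_y\geq-C_0\theta
\end{equation*}
over $B$, with constants independent of $y$. We fix $\nu$ so large that $\nu\theta+\operatorname{Ric}\theta\geq(2C_0+1)\theta$ over $B$.

The manifold $Y_D$ is K\"ahler and weakly pseudoconvex. The $L^2$-existence theorem of H\"ormander and Demailly \cite{D1}, applied to
$L\otimes K_Y^{-1}$, therefore gives the following.

\begin{proposition}\label{prop:L2}
Let $\psi$ be a plurisubharmonic function on $Y_D$, or the sum of such a function and some $G_y$. If $\alpha$ is a $\dbar$-closed $L$-valued
$(0,1)$-form on $Y_D$, then there is a solution to $\dbar u=\alpha$ with
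\begin{equation*}
\int_{Y_D}|u|_L^2e^{-2\psi}\,dV_\theta\leq C\int_{Y_D}|\alpha|_L^2e^{-2\psi}\,dV_\theta,
\end{equation*}
provided that the right hand side is finite.
\end{proposition}

If $D'\Subset D$, $y\in Y_{D'}$, and $s$ is a holomorphic section of $L$ on $Y_D$, then we have the mean value inequality
\begin{equation}\label{eq:mean}
|s(y)|_L^2\leq C\rho^{-2n}\int_{d(\cdot,y)<\rho}|s|_L^2\,dV_\theta,\qquad 0<\rho\leq c.
\end{equation}
Let $a$ be a holomorphic tuple in $D$, generically non-vanishing on $V\cap D$, with $|a|\leq2$. Then $|a|\leq|a(y)|+C\rho$ on the domain of integration in
\eqref{eq:mean}. Taking $\rho=c|a(y)|$ we find that, for fixed $k>n$,
\begin{equation}\label{eq:pointwise}
|s|_L^2\leq C|a|^{2(k-n)}\int_{Y_D}|s|_L^2|a|^{-2k}\,dV_\theta\quad\text{on } Y_{D'},
\end{equation}
where $C$ is independent of $a$. The same estimates hold for holomorphic functions.

\section{Division with uniform exponents}\label{sec:div}

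In this section we insert singular weights in the formulas of Section~\ref{ssec:weights}. Local irreducibility is not needed here.

\begin{proposition}\label{prop:div}
There are positive integers $\mu$ and $\mu'$ such that the following holds. Let $D'\Subset D$, let $a=(a_1,\ldots,a_q)$ be a holomorphic tuple
in $D$ with $|a|\leq2$, and let $h\in\hol(V\cap D)$.
\begin{itemize}
\item[(i)] If $\ell\geq1$ and $|h|\leq|a|^{\mu+\ell-1}$ on $V\cap D$, then
\begin{equation*}
h=\sum_{|\alpha|=\ell}Q_\alpha a^\alpha\quad\text{on } V\cap D',
\end{equation*}
where $Q_\alpha\in\hol(D')$ and $|Q_\alpha|\leq C$.
\item[(ii)] If $h$ is a section of the ideal $(e_1,\ldots,e_r)$ and $|h|\leq|a|^{\mu'}$ on $V\cap D$, then
\begin{equation*}
h=\sum_{i,j}Q_{ij}a_ie_j\quad\text{on } V\cap D',
\end{equation*}
where $Q_{ij}\in\hol(D')$ and $|Q_{ij}|\leq C$.
\end{itemize}
The constant $C$ may depend on $q$ and $\ell$, but not on $a$ or $h$.
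\end{proposition}

Part (i) is a version with bounds of the uniform Brian\c con--Skoda theorem, proved by Huneke \cite{Hu} in the algebraic setting and by
Andersson--Samuelsson--Sznajdman \cite{ASS} in the analytic; see also \cite{AW2}, where structure forms are used. Part (ii) is related to the uniform
Artin--Rees lemma, \cite{Hu}, \cite{Sz}. Since we need the bounds we give a proof. The weight that we use goes back to Berndtsson \cite{Be}.

Let $K\subset D$ be as in Section~\ref{ssec:weights}. We say that a form $w$, smooth where $a\neq0$, is of \emph{type} $k\geq0$ if its
derivatives in $\zeta,\bar\zeta$ of order $j$ are bounded by $C_j|a|^{-k-j}$ on $K$ for all $j$. The constants are required to be
uniform in $a$, in $z\in D'$, and in all other parameters. Types add under exterior products, and since $|a|\leq2$, a form of type $k$ is also of
type $k+1$.

\begin{lemma}\label{lma:order}
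Let $\pi\colon W\to\Omega$ be a proper holomorphic map from a complex manifold, and let $T$ be a current on $W$ of order at most $m$ near
$\pi^{-1}(\overline B)$. Let $h$ be holomorphic on $\pi^{-1}(D)$ with $|h|\leq|\pi^*a|^{k+m+1}$. If $w$ is a smooth form of type $k$ with support in $K$,
then
\begin{equation*}
\Big|\int_W T\wedge h\,\pi^*w\Big|\leq C\sup_{\operatorname{supp}w}|a|.
\end{equation*}
\end{lemma}

\begin{proof}
The tuple $\pi^*a$ is Lipschitz continuous near $\pi^{-1}(K)$ with a uniform constant. By the Cauchy estimates, the derivatives of $h$ of order
$j\leq m$ at $y\in\pi^{-1}(K)$ are therefore bounded by
\begin{equation*}
C\rho^{-j}(|\pi^*a(y)|+\rho)^{k+m+1},\qquad 0<\rho\leq c.
\end{equation*}
Take $\rho=c|\pi^*a(y)|$, or let $\rho\to0$ if $\pi^*a(y)=0$. We get the bound $C|\pi^*a(y)|^{k+m+1-j}$. By the chain rule, the derivatives of $\pi^*w$ of
order $j$ are bounded by $C|\pi^*a|^{-k-j}$. Hence all derivatives of $h\,\pi^*w$ of order at most $m$ are bounded by $C|\pi^*a|$, and the lemma follows.
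\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
The $(1,0)$-forms
\begin{equation*}
\tau_j=\frac1{2\pi i}\sum_{k=1}^N\Big(\int_0^1\frac{\partial a_j}{\partial\zeta_k}\big(z+t(\zeta-z)\big)\,dt\Big)d\zeta_k
\end{equation*}
are of type $0$ and satisfy $\delta_{\zeta-z}\tau_j=a_j(\zeta)-a_j(z)$. Where $a(\zeta)\neq0$ we put
\begin{equation*}
\sigma=\sum_j\frac{\overline{a_j(\zeta)}\,\tau_j}{|a(\zeta)|^2},\qquad
v=1-\nabla\sigma=\sum_j\frac{a_j(z)\overline{a_j(\zeta)}}{|a(\zeta)|^2}+\dbar\sigma.
\end{equation*}
Fix a smooth function $\chi\colon\mathbb R\to[0,1]$ that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and let $\chi_\epsilon=\chi(|a(\zeta)|/\epsilon)$ for $0<\epsilon<1$.
Then $\chi_\epsilon$ is of type $0$, and
\begin{equation*}
v_\epsilon=1-\nabla(\chi_\epsilon\sigma)
\end{equation*}
is a smooth weight that is equal to $v$ where $|a|>2\epsilon$.

Both $v$ and $v_\epsilon$ are sums of a function of type $1$ and a $(1,1)$-form of type $2$. In their powers of order $N+\ell$, each term
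contains at most $N$ factors of bidegree $(1,1)$. These powers are thus of type $2N+\ell$. Moreover, each term of $v^{N+\ell}$ contains at least
$\ell$ scalar factors, and so
\begin{equation*}
v^{N+\ell}=\sum_{|\alpha|=\ell}a(z)^\alpha w_\alpha,
\end{equation*}
where the $w_\alpha$ are of type $2N+\ell$ and holomorphic in $z$.

Write $\omega=\pi_*T$ as in Section~\ref{ssec:res}, let $m$ be the order of $T$ near $\pi^{-1}(\overline B)$, and put $\mu=2N+m+2$. Assume that $h$ is as in (i).
For a smooth form $w$, holomorphic in $z$, let
\begin{equation*}
\mathscr P(w)=\int_Vh\,\omega\wedge\xi(w\wedge g^0)\in\hol(D').
\end{equation*}
Since $\mu+\ell-1=(2N+\ell)+m+1$, Lemma~\ref{lma:order} shows that $|\mathscr P(w)|\leq C\sup_{\operatorname{supp}w}|a|$ if $w$ is of type $2N+\ell$.
This applies to $\chi_\epsilon w_\alpha$. It also applies to
\begin{equation*}
(\chi_{\epsilon'}-\chi_\epsilon)w_\alpha,\quad\epsilon'<\epsilon,\qquad\text{and}\qquad v_\epsilon^{N+\ell}-\chi_\epsilon v^{N+\ell},
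\end{equation*}
which are smooth and have support where $|a|\leq2\epsilon$. It follows that $\mathscr P(\chi_\epsilon w_\alpha)$ converges uniformly in $D'$ to a
holomorphic function $Q_\alpha$ with $|Q_\alpha|\leq C$. Moreover, by \eqref{eq:trace},
\begin{equation*}
h=\mathscr P(v_\epsilon^{N+\ell})=\sum_{|\alpha|=\ell}a^\alpha\mathscr P(\chi_\epsilon w_\alpha)+O(\epsilon)
\end{equation*}
on $V\cap D'$. Letting $\epsilon\to0$ we get (i).

To prove (ii), let $f_1$ be the tuple consisting of $e_1,\ldots,e_r$ and a set of generators of $\J_V$, and let $\I$, $U$, and $R$ be the associated
objects. Let $m'$ be the order of $U$ near $\overline B$, and put
\begin{equation*}
\ell_0=2N+m'+2,\qquad\mu'=\mu+\ell_0-1.
\end{equation*}
Choose $D''$ with $D'\Subset D''\Subset D$. By (i), $h$ has an extension $\Phi\in\hol(D'')$ with $|\Phi|\leq C|a|^{\ell_0}$. It is a section of $\I$, and
so $\Phi R=0$. If $g^0$ and $K$ now refer to the pair $D'\Subset D''$, then \eqref{eq:formula} becomes
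\begin{equation*}
\Phi(z)=f_1(z)\int_\zeta\Phi\,H^1U\wedge v_\epsilon^{N+1}\wedge g^0,\qquad z\in D'.
\end{equation*}
We repeat the argument above with $\ell=1$, applying Lemma~\ref{lma:order} to the identity map and the current $U$. It shows that the integral
tends to $\sum_ia_i(z)Q_i(z)$, where the $Q_i$ are holomorphic vectors in $D'$ with $|Q_i|\leq C$. Restricting to $V$ we get (ii).
\end{proof}

Since germs can be represented in small balls and multiplied by constants, part (i) has the following consequence.

\begin{corollary}\label{cor:BS}
Let $x\in V\cap B$, let $\fa\subset\hol_{V,x}$ be generated by the tuple $a$, and let $h\in\hol_{V,x}$. If $|h|$ is bounded by a constant times
$|a|^{\mu+\ell-1}$ near $x$, then $h\in\fa^\ell$.
\end{corollary}

\section{Bergman functions along the fibers}\label{sec:bergman}

Let $\varphi\leq0$ be plurisubharmonic on $V\cap D$. For sections $s$ of $L$ on $Y_D$ and points $y\in Y_D$ we put
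\begin{equation*}
\|s\|_\varphi^2=\int_{Y_D}|s|_L^2e^{-2\varphi}\,dV_\theta,\qquad
\beta_\varphi(y)=\sup\big\{|s(y)|_L;\ s\in H^0(Y_D,L),\ \|s\|_\varphi\leq1\big\}.
\end{equation*}
The supremum is the norm of a bounded functional on a Hilbert space, so it is attained. Since $\varphi\leq0$ we have
\begin{equation}\label{eq:monotone}
\beta_{k\varphi}\leq\beta_\varphi,\qquad k\geq1.
\end{equation}
The arguments for the next lemma are those of Demailly's approximation theorem, \cite{D2}.

\begin{lemma}\label{lma:bergman}
Let $D'\Subset D$. The following holds on $Y_{D'}$.
\begin{itemize}
\item[(i)] If $s$ is holomorphic and $\|s\|_\varphi\leq1$, then $|s|_L$ is bounded by $C$ and Lipschitz continuous with constant $C$. The same is true for $\beta_\varphi$.
\item[(ii)] $e^\varphi\leq C\beta_\varphi$.
\item[(iii)] $\beta_{k\varphi}\leq C_k\beta_\varphi^{\,k-n}$ for $k>n$.
\end{itemize}
\end{lemma}

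\begin{proof}
Since $e^{-2\varphi}\geq1$, part (i) follows from \eqref{eq:mean} and the Cauchy estimates.

To see (ii), let $y\in Y_{D'}$ with $\varphi(y)>-\infty$, and take a coordinate ball in $Y_D$ with center $y$ and radius $c$ on which $L$ is trivial. By \eqref{eq:OT} there
is a holomorphic section $s_0$ on this ball with $|s_0(y)|_L=e^{\varphi(y)}$ and $\int|s_0|_L^2e^{-2\varphi}dV_\theta\leq C$. Let $\vartheta$ be a cut-off function in
the ball that is $1$ on the ball of half the radius. As $G_y\geq-C$ on the support of $\dbar\vartheta$, Proposition~\ref{prop:L2} gives a solution
to $\dbar u=s_0\dbar\vartheta$ with
\begin{equation*}
\int_{Y_D}|u|_L^2e^{-2\varphi-2G_y}\,dV_\theta\leq C.
\end{equation*}
Now $u$ is holomorphic near $y$ and $e^{-2G_y}$ is not integrable there, so $u(y)=0$. Thus $s=\vartheta s_0-u$ is holomorphic,
$|s(y)|_L=e^{\varphi(y)}$, and $\|s\|_\varphi\leq C$.

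By (i) and (ii), applied to a slightly larger ball than $D'$, we have $e^\varphi\leq C(\beta_\varphi(y)+\rho)$ within distance $\rho\leq c$ from $y\in Y_{D'}$.
If $\|s\|_{k\varphi}\leq1$, then \eqref{eq:mean} therefore gives
\begin{equation*}
|s(y)|_L\leq C_k\rho^{-n}(\beta_\varphi(y)+\rho)^k.
\end{equation*}
We get (iii) by taking $\rho=c\beta_\varphi(y)$, or by letting $\rho\to0$ if $\beta_\varphi(y)=0$.
\end{proof}

The following comparison between different points of a fiber is the main step in the proof of Theorem~\ref{thm:ext}. It can be seen as a
metric counterpart of Izumi's theorem \cite{Iz} and of its uniform version in \cite{P1}. Recall that $r$ is the number of generators in \eqref{eq:pushL}.

\begin{proposition}\label{prop:fiber}
Let $\Lambda=(n+r+2)^r$ and let $D'\Subset D$. If $y,y'\in Y_{D'}$ and $p(y)=p(y')$, then
\begin{equation*}
\beta_\varphi(y')\geq c\,\beta_{\Lambda\varphi}(y).
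\end{equation*}
\end{proposition}

\begin{proof}
Let $x=p(y)$ and $F=p^{-1}(x)$. For $j=0,\ldots,r$ put
\begin{equation*}
\varphi_j=(n+r+2)^{r-j}\varphi,\qquad\beta_j=\beta_{\varphi_j},
\end{equation*}
so that $\beta_0=\beta_{\Lambda\varphi}$ and $\beta_r=\beta_\varphi$. By \eqref{eq:monotone} and Lemma~\ref{lma:bergman}~(iii),
\begin{equation}\label{eq:ladder}
\beta_0\leq\beta_1\leq\cdots\leq\beta_r,\qquad\beta_{j-1}\leq C\beta_j^{\,r+2}
\end{equation}
on $F$. Let $0<\epsilon<1$, put $t=\epsilon\beta_0(y)$, and assume that $\beta_r(y')<t$; in particular $t>0$. We will reach a contradiction if $\epsilon$ is smaller than
a constant that is independent of $\varphi$, $y$, and $y'$.

For each $j$ we have $\beta_j(y')<t<\beta_j(y)$. Since $\beta_j$ is continuous and $F$ is connected, there is a point $y_j\in F$ with
$\beta_j(y_j)=t$. Choose $s_j\in H^0(Y_D,L)$ with $\|s_j\|_{\varphi_j}\leq1$ and $|s_j(y_j)|_L=t$. Identify each line $L_{y_j}$ isometrically with $\C$, and
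consider the square matrix
\begin{equation*}
S=\big(s_i(y_j)\big)_{0\leq i,j\leq r}.
\end{equation*}
All its entries are bounded by $C$, and the diagonal entries have modulus $t$. If $i<j$, then by \eqref{eq:ladder},
\begin{equation*}
|s_i(y_j)|_L\leq\beta_i(y_j)\leq\beta_{j-1}(y_j)\leq Ct^{r+2}.
\end{equation*}
Every term in the expansion of $\det S$, except for the diagonal one, contains an entry with $i<j$. Hence
\begin{equation*}
|\det S|\geq t^{r+1}-Ct^{r+2}.
\end{equation*}
Since $t\leq C\epsilon$, it follows that $S$ has rank $r+1$ if $\epsilon$ is small enough.

On the other hand, by \eqref{eq:pushL} there are $Q_{ik}\in\hol_{V,x}$ such that $s_i=\sum_{k=1}^rQ_{ik}e_k$ as sections of $L$ in a neighborhood of $F$.
The functions $Q_{ik}$ are constant on $F$, and so
\begin{equation*}
s_i(y_j)=\sum_{k=1}^rQ_{ik}(x)e_k(y_j)\quad\text{in } L_{y_j}.
\end{equation*}
Thus $S$ has rank at most $r$, which is a contradiction.
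\end{proof}

A point of $V$ close to $x$ need not have a preimage close to $p^{-1}(x)$, with bounds that are uniform in $x$. However, by \eqref{eq:Loj} we can pass between
the two by way of a third fiber.

\begin{proposition}\label{prop:tube}
Let $D'\Subset D$. There is a constant $0<c_0<1$, smaller than the distance from $D'$ to $\partial D$, such that if $x\in V\cap D'$, $\varphi(x)>-\infty$, and
$\delta=c_0e^{\kappa\Lambda\varphi(x)}$, then
\begin{equation*}
\int_{\{y\in Y;\ |p(y)-x|<\delta\}}e^{-2\varphi}\,dV_\theta\leq C\delta^{-2n-2}.
\end{equation*}
\end{proposition}

\begin{proof}
Choose $D''$ with $D'\Subset D''\Subset D$; we will use Lemma~\ref{lma:bergman} and Proposition~\ref{prop:fiber} on $Y_{D''}$. Put
$t=e^{\Lambda\varphi(x)}\leq1$, so that $\delta=c_0t^\kappa$, and fix $y_1\in p^{-1}(x)$. Let $y_2$ be any point with $|p(y_2)-x|<\delta$. By \eqref{eq:Loj} there are
points $y_1',y_2'$ in a common fiber such that $d(y_j,y_j')\leq Cc_0^{1/\kappa}t$. If $c_0$ is small, then all four points are in $Y_{D''}$, and we get successively
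\begin{align*}
\beta_{\Lambda\varphi}(y_1')&\geq\beta_{\Lambda\varphi}(y_1)-Cc_0^{1/\kappa}t\geq(c-Cc_0^{1/\kappa})t,\\
\beta_\varphi(y_2)&\geq\beta_\varphi(y_2')-Cc_0^{1/\kappa}t\geq c\beta_{\Lambda\varphi}(y_1')-Cc_0^{1/\kappa}t,
\end{align*}
where $c$ and $C$ do not depend on $c_0$. We can thus fix $c_0$ so small that $\beta_\varphi(y_2)\geq ct$.

By Lemma~\ref{lma:bergman}~(i) there is then a holomorphic section $s$ with $\|s\|_\varphi\leq1$ such that $|s|_L\geq ct/2$ on a ball with center $y_2$ and radius $c't$, where
$c'>0$ is a constant. The integral of $e^{-2\varphi}$ over this ball is at most $Ct^{-2}$. Since $Y$ has real dimension $2n$ and $p^{-1}(\overline B)$ is compact, the domain of
integration is covered by at most $Ct^{-2n}$ such balls. The proposition follows since $\delta\leq t$.
\end{proof}

\section{Extension from a point}\label{sec:ext}

The pullback to $Y$ of the Euclidean volume form on $V$ is bounded by a constant times $dV_\theta$. Theorem~\ref{thm:ext} is therefore contained in
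the following statement.

\begin{theorem}\label{thm:extY}
Let $\lambda=r\kappa\Lambda(\mu'+2n+2)$ and let $D'\Subset D$. If $\varphi\leq0$ is plurisubharmonic on $V\cap D$, $x\in V\cap D'$, and $\varphi(x)>-\infty$, then
there is an $f\in\hol(D')$ with
\begin{equation*}
f(x)=1,\qquad\int_{Y_{D'}}|f|^2e^{-2\varphi}\,dV_\theta\leq Ce^{-2\lambda\varphi(x)}.
\end{equation*}
\end{theorem}

\begin{proof}
Let $\delta$ be as in Proposition~\ref{prop:tube}, and put
\begin{equation*}
k=\mu'+n,\qquad\Gamma=\delta^{-(k+n+2)}\geq1.
\end{equation*}
We first approximate the generators $e_j$ at $x$. With $\chi$ as in Section~\ref{sec:div}, the function $\vartheta=1-\chi(2|z-x|/\delta)$ is $1$ for $|z-x|\leq\delta/2$ and $0$ for
$|z-x|\geq\delta$, and $|\dbar\vartheta|\leq C/\delta$ on $Y$. By Proposition~\ref{prop:tube},
\begin{equation*}
\int_{Y_D}|e_j\dbar\vartheta|_L^2\,e^{-2\varphi}|z-x|^{-2k}\,dV_\theta\leq C\delta^{-2-2k}\delta^{-2n-2}=C\Gamma^2.
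\end{equation*}
Proposition~\ref{prop:L2}, with $\psi=\varphi+k\log|z-x|$, gives $u_j$ such that $\dbar u_j=e_j\dbar\vartheta$ and
\begin{equation}\label{eq:uj}
\int_{Y_D}|u_j|_L^2\,e^{-2\varphi}|z-x|^{-2k}\,dV_\theta\leq C\Gamma^2.
\end{equation}
Then $s_j=\vartheta e_j-u_j$ is a holomorphic section of $L$ on $Y_D$. By \eqref{eq:uj} and Proposition~\ref{prop:tube},
\begin{equation}\label{eq:sj}
\|s_j\|_\varphi\leq C\Gamma.
\end{equation}

Let $h_j=s_j-e_j=-(1-\vartheta)e_j-u_j$. By \eqref{eq:pushL}, $h_j$ is a holomorphic function on $V\cap D$ and a section of the ideal
$(e_1,\ldots,e_r)$. Since $\varphi\leq0$ and $1-\vartheta$ vanishes for $|z-x|\leq\delta/2$, \eqref{eq:uj} implies that
\begin{equation*}
\int_{Y_D}|h_j|_L^2|z-x|^{-2k}\,dV_\theta\leq C\Gamma^2.
\end{equation*}
Choose $D''$ with $D'\Subset D''\Subset D$. From \eqref{eq:pointwise} we get
\begin{equation*}
|h_j|\leq C\Gamma|z-x|^{\mu'}\quad\text{on } V\cap D''.
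\end{equation*}
We now apply Proposition~\ref{prop:div}~(ii) to the balls $D'\Subset D''$ and the tuple $a=z-x$; recall that the constant there is independent of $a$. We
obtain an $r\times r$ matrix $Q$ of holomorphic functions in $D'$ such that $Q(x)=0$, $|Q|\leq C\Gamma$, and
\begin{equation*}
s=(I+Q)e\quad\text{on } V\cap D',
\end{equation*}
where $s=(s_1,\ldots,s_r)$ and $e$ are regarded as columns.

Let $f=\det(I+Q)$. Then $f(x)=1$, and by Cramer's rule $fe=\operatorname{adj}(I+Q)s$. Since $|e|_L\geq c$ it follows that
$|f|\leq C\Gamma^{r-1}|s|_L$ on $Y_{D'}$. In view of \eqref{eq:sj} we conclude that
\begin{equation*}
\int_{Y_{D'}}|f|^2e^{-2\varphi}\,dV_\theta\leq C\Gamma^{2r}=C\delta^{-2r(\mu'+2n+2)}\leq Ce^{-2\lambda\varphi(x)}.\qedhere
\end{equation*}
\end{proof}

\begin{remark}
Theorem~\ref{thm:extY} gives a substitute on $V$ for the two-sided estimate in Demailly's approximation theorem. Let $\varphi_k$ be the supremum of
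$k^{-1}\log|f|$ over all $f\in\hol(V\cap D')$ with $\int_{Y_{D'}}|f|^2e^{-2k\varphi}dV_\theta\leq1$. By the theorem and the mean value inequality,
\begin{equation*}
\lambda\varphi(x)-\frac Ck\leq\varphi_k(x)\leq\sup_{z\in V,\ |z-x|<\rho}\varphi(z)+\frac1k\log\frac C{\rho^n}
\end{equation*}
for all $x\in V\cap D'$, singular or not, and all $\rho$ smaller than the distance from $x$ to $\partial D'$.
\end{remark}

\section{Symbolic powers}\label{sec:symb}

\subsection{Complex spaces}

The strategy is that of \cite{ELS}: integrability against a suitable weight forces membership in $\fa$, and the extension theorem supplies
enough integrable functions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that some $\hol_{X,x}$ is not a domain, and let $\fp$ be one of its minimal primes. Then $\fp\neq0$. The localization at $\fp$ is a field,
so $\fp^{(k)}=\fp$ for all $k$. Since $\bigcap_\ell\fp^\ell=0$, (ii) cannot hold.

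Assume now (i). A locally irreducible space is locally of pure dimension, and at isolated points there is nothing to prove. By compactness it is
therefore enough to find one $b$ for all points $x_0\in V\cap B$, where $V$ is as in Theorem~\ref{thm:ext}. We will show that any integer
\begin{equation}\label{eq:b}
b\geq\lambda\mu(n+\mu)
\end{equation}
will do.

Let $\fa\subset\hol_{V,x_0}$ be generated by the tuple $a=(a_1,\ldots,a_q)$, and let $u\in\fa^{(b\ell)}$. Thus $hu\in\fa^{b\ell}$ for some non-zerodivisor $h$ on
$\hol_{V,x_0}/\fa$. We may assume that $\fa$ is a proper ideal and that $u\neq0$. Then $h\neq0$, and $\fa\neq0$ since $\hol_{V,x_0}$ is a domain. Choose a ball $D$ with center $x_0$ so
small that the following holds, after multiplying $a$, $u$, and $h$ by constants.
\begin{itemize}
\item The germs $a$, $u$, and $h$ have representatives in $D$ that are bounded by $1$ and generically non-vanishing on $V\cap D$.
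\item $|hu|\leq C|a|^{b\ell}$ on $V\cap D$.
\item Multiplication by $h$ is injective on the sheaf $\hol_V/(a)$ over $V\cap D$.
\end{itemize}
The last condition can be met since the kernel is coherent and has zero stalk at $x_0$. In the rest of the proof the constants may depend on
$a$, $u$, $h$, and $\ell$. Put
\begin{equation*}
t=\frac{n+\mu}{b\ell}\leq1,\qquad\varphi=t\log|u|\leq0.
\end{equation*}
Then
\begin{equation}\label{eq:weight}
e^{-2\varphi}=|u|^{-2t}\geq c|h|^{2t}|a|^{-2(n+\mu)}\geq c|h|^2|a|^{-2(n+\mu)}.
\end{equation}

Let $D''\Subset D'\Subset D$ be balls with center $x_0$, and let $x\in V\cap D''$ be a point with $u(x)\neq0$. By Theorem~\ref{thm:extY} there is an
$f\in\hol(D')$ with
\begin{equation}\label{eq:f}
f(x)=1,\qquad\int_{Y_{D'}}|f|^2e^{-2\varphi}\,dV_\theta\leq C|u(x)|^{-2\lambda t}.
\end{equation}
We claim that $f$ is a section of the ideal $(a)$ on $V\cap D'$. By \eqref{eq:weight} and \eqref{eq:f}, the function $|hf|^2|a|^{-2(n+\mu)}$ is integrable on
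$Y_{D'}$. It follows from \eqref{eq:pointwise} that $|hf|$ is bounded by a constant times $|a|^\mu$ on each compact subset of $V\cap D'$. By Corollary~\ref{cor:BS}, $hf$ is a section of
$(a)$. The claim follows since multiplication by $h$ is injective on $\hol_V/(a)$.

The sections of $(a)$ form a closed subspace of the Fr\'echet space $\hol(V\cap D')$, and by Cartan's Theorem~B the map $(Q_j)\mapsto\sum Q_ja_j$ is onto this subspace.
By the open mapping theorem there is a compact set $K'\subset V\cap D'$, independent of $f$, such that $f=\sum Q_ja_j$ with
\begin{equation*}
\sup_{V\cap D''}|Q_j|\leq C\sup_{K'}|f|\leq C|u(x)|^{-\lambda t}.
\end{equation*}
The last inequality follows from \eqref{eq:f} and the mean value inequality on $Y$. Evaluating at $x$ we get
\begin{equation*}
1=|f(x)|\leq C|u(x)|^{-\lambda t}|a(x)|,
\end{equation*}
where $C$ does not depend on $x$. Hence $|u|\leq C|a|^{1/(\lambda t)}$ on all of $V\cap D''$. By \eqref{eq:b},
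\begin{equation*}
\frac1{\lambda t}=\frac{b\ell}{\lambda(n+\mu)}\geq\mu\ell\geq\mu+\ell-1,
\end{equation*}
and so $u\in\fa^\ell$ by Corollary~\ref{cor:BS}.
\end{proof}

\subsection{Algebraic varieties}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The ring $A$ is a localization of a finitely generated algebra $A'\subset A$ over a field $\Bbbk$ of characteristic zero. Replacing $A'$ by its normalization, which is
finite over $A'$ and contained in $A$, we may assume that $A'$ is normal. Write $A'=A_0\otimes_{\Bbbk_0}\Bbbk$, where $\Bbbk_0\subset\Bbbk$ is a finitely generated field and $A_0$ is a
finitely generated $\Bbbk_0$-algebra. By faithfully flat descent $A_0$ is normal. Fix an embedding $\Bbbk_0\to\C$. Since the characteristic is zero,
$A_\C=A_0\otimes_{\Bbbk_0}\C$ is normal as well. The associated complex space $X$ is normal, and it is an open subset of a compact normal space, namely the
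normalization of a projective closure. By Theorem~\ref{thm:main} there is thus one integer $b$ that works for all the rings $\hol_{X,x}$.

Let $\fa\subset A$ be an ideal and assume that $hu\in\fa^{b\ell}$, where $h$ is a non-zerodivisor on $A/\fa$. Put $\fa'=\fa\cap A'$. After multiplying $u$ and $h$ by units of
$A$ we may assume that $u,h\in A'$ and $hu\in(\fa')^{b\ell}$. Choose a finitely generated field $\Bbbk_1$, with $\Bbbk_0\subset\Bbbk_1\subset\Bbbk$, such that
$A_1=A_0\otimes_{\Bbbk_0}\Bbbk_1$ contains $u$, $h$, a finite set of generators of $\fa'$, and the coefficients that express $hu$ in terms of products of these generators. Let $\fa_1\subset A_1$ be
the ideal with the same generators. Then $hu\in\fa_1^{b\ell}$. Moreover $A_1/\fa_1\subset A'/\fa'\subset A/\fa$, so $h$ is a non-zerodivisor on $A_1/\fa_1$.

The embedding of $\Bbbk_0$ extends to an embedding $\Bbbk_1\to\C$, and then $A_\C=A_1\otimes_{\Bbbk_1}\C$. For each $x\in X$ the map $A_1\to\hol_{X,x}$ is flat. Hence multiplication by $h$
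is injective on $\hol_{X,x}/\fa_1\hol_{X,x}$, and by the choice of $b$ we get $u\in\fa_1^\ell\hol_{X,x}$. Since $\hol_{X,x}$ is faithfully flat over the localization of $A_\C$ at $x$, and $x$ is arbitrary,
$u\in\fa_1^\ell A_\C$. Finally, $A_\C$ is faithfully flat over $A_1$, so $u\in\fa_1^\ell\subset\fa^\ell$.
\end{proof}

\section{Sharpness of the statements}\label{sec:sharp}

The following standard singularities show that neither $b$ nor $\lambda$ can be bounded in terms of the dimension.

\begin{example}\label{ex:Ak}
Let $V=\{z_1z_2=z_3^k\}\subset\C^3$, $k\geq2$, which is a normal surface, and let $\fp=(z_1,z_3)\subset\hol_{V,0}$. Since $z_2^jz_1^j=z_3^{kj}$ we have $z_1^j\in\fp^{(kj)}$. By
restricting to the $z_1$-axis we see that $z_1^j\notin\fp^{j+1}$. Letting $j\to\infty$ we find that $b\geq k$.

Next let $D'\Subset D$ be centered at $0$, let $\varphi=k^{-1}\log|z_1|$ and $x=(t,0,0)$, and let $f$ be as in Theorem~\ref{thm:ext}. Along the punctured $z_2$-axis, $(z_2,z_3)$ are
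coordinates on $V$ and $e^{-2\varphi}$ is locally comparable to $|z_3|^{-2}$. Thus $f$ vanishes on this axis, and in particular $f(0)=0$. By the mean value
inequality on $V_{reg}$ and the maximum principle, $|f|\leq C|t|^{-\lambda/k}$ in a fixed neighborhood of $0$ in $V$. The open mapping theorem, applied to the maximal ideal at
$0$, now gives $1=|f(x)|\leq C|t|^{1-\lambda/k}$ for small $t$. Hence $\lambda\geq k$.
\hfill$\qed$
\end{example}

The necessity in Theorem~\ref{thm:main} was shown by means of the ideal of a local branch, which in general is not algebraic. In dimension
at least two there is also an algebraic obstruction.

\begin{proposition}
Let $X$ be an irreducible complex projective variety of dimension at least $2$. There is an integer $b$ such that \eqref{eq:USTP} holds for all $\ell$ and all prime ideals
in the algebraic local rings of $X$ if and only if $X$ is locally irreducible as a complex space.
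\end{proposition}

\begin{proof}
If $X$ is locally irreducible, then the statement at closed points follows from Theorem~\ref{thm:main} by faithful flatness, as above, and it passes to the other points by localization.

Otherwise there is a closed point, with local ring $(A,\fm)$, such that the normalization $\tilde A$ has two different maximal ideals $\fm_1$ and $\fm_2$. Take
$h\in A$, $h\neq0$, with $h\tilde A\subset A$. Since $\fm_1$ has height at least $2$, prime avoidance gives a $w\in\fm_1$ that belongs neither to $\fm_2$ nor to any
minimal prime of $h\tilde A$. Let $\tilde\fp\subset\fm_1$ be a minimal prime of $w\tilde A$, and let $\fp=\tilde\fp\cap A$. As $\tilde\fp$ has height one and contains $w$, we have
$h\notin\fp$. For each $k\geq1$ the element $hw^k$ belongs to $A$ and
\begin{equation*}
h^{k-1}\cdot hw^k=(hw)^k\in\fp^k,
\end{equation*}
so $hw^k\in\fp^{(k)}$. By Krull's intersection theorem there is an $\ell$ with $h\notin\fm_2^\ell\tilde A_{\fm_2}$. Since $w$ is a unit in $\tilde A_{\fm_2}$ and $\fp\subset\fm\subset\fm_2$, it follows
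that $hw^k\notin\fp^\ell$. Thus no symbolic power of $\fp$ is contained in $\fp^\ell$.
\end{proof}

\end{document}
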